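# Closed string topology in all genera is a simple homotopy invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a chain-level, all-genus extension of the Chas–Sullivan Lie bialgebra for every closed oriented smooth manifold of dimension at least four, with arbitrary fundamental group and rational coefficients. The operations cut and reconnect loops locally, and a normalization equation makes them canonical. We prove that the whole structure is invariant under simple homotopy equivalence. In particular it does not detect exotic smooth structures, even in dimension four.

## 1. Introduction

Coefficients are rational. For a space $X$ with free loop space $LX$, put $\mathbb H(X)=H_*^{S^1}(LX,X)$. Chas and Sullivan [CS] showed that, for an oriented $d$-manifold $M$, cutting and reconnecting loops makes $\mathbb H(M)$ an involutive Lie bialgebra, with bracket $c_2$ and cobracket $s_2$. Their "General Program" calls for chain-level operators of every genus. Sullivan later conjectured that the full range of string operations is not homotopy invariant (see [NS1]). This leaves two problems: to construct the all-genus theory, and to find out how much of the manifold it sees.

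The expected structure is an *IBL$_\infty$ algebra* [CFL]. Put $m=d-3$, $|\hbar|=2m$ and $|\lambda|=0$. Given a complex, let $V$ be its shift upward by $m$. One asks for maps $\mathfrak p_{k,l,g}:\mathrm{Sym}^kV\to \mathrm{Sym}^lV$, for $k,l\ge1$ and $g\ge0$, with $\mathfrak p_{1,1,0}$ the differential, such that

$$\Delta=\sum \lambda^{k+l+2g-2}\,\hbar^{k+g-1}\,\hat{\mathfrak p}_{k,l,g}\tag{1}$$

has degree $-1$ and square zero. The hat means applying the map to all choices of $k$ factors. These structures transfer to homology, and a quasi-isomorphism induces an isomorphism of the transferred structures [CFL].

**Previous results.**

- Sullivan [S] announced a general chain-level theory and sketched a construction.
- Work of Cieliebak–Fukaya–Latschev, Naef–Willwacher and Cieliebak–Volkov [CFL, NW, CV] gives an IBL$_\infty$ structure on cyclic words in the real homology of $M$. This models the loop space when $M$ is simply connected.
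- For arbitrary fundamental group, Irie [I] constructed chain-level operations with one output. Rivera and Takeda [RT] gave local models of the loop product and coproduct, and conjectured a similar local origin for the IBL$_\infty$ structure modulo constant loops.
- The loop product is homotopy invariant [CKS], but the integral loop coproduct is not [N]. Naef–Safronov and Kenigsberg–Porcelli proved that the coproduct is a simple homotopy invariant [NS1, KP]. These results concern binary operations only.

**Theorem.** *Let $d\ge4$, and let $K$ be a finite connected simplicial complex which is an oriented Poincaré complex of dimension $d$. Its fundamental group is arbitrary.*

**(A)** *$\mathbb H(K)$ carries an IBL$_\infty$ structure, defined at the chain level by equations (6) below. It is independent of all choices, up to an isomorphism whose linear part is the identity.*

**(B)** *Suppose $K$ is a smooth triangulation of a closed manifold. Then $\mathfrak p_{2,1,0}$ and $2\mathfrak p_{1,2,0}$ induce $c_2$ and $s_2$, up to sign conventions. All the operations are local: on the $i$-th barycentric subdivision they can be chosen so that each term of $\mathfrak p_{k,l,g}$ changes its input loops only within a set of diameter at most $\varepsilon_i(k,l,g)$, where $\varepsilon_i(k,l,g)\to0$.*

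**(C)** *For every orientation-preserving simple homotopy equivalence $K\to K'$, the induced map $\mathbb H(K)\to\mathbb H(K')$ is the linear part of an IBL$_\infty$ isomorphism.*

Homeomorphisms are simple [Ch], so we obtain the following.

**Corollary.** *This all-genus theory takes the same value on all smooth structures of a closed oriented topological manifold of dimension $d\geq4$. If the Whitehead group of the fundamental group vanishes, it depends only on the oriented homotopy type.*

**Scope.** The binary operations do not determine the higher ones, so the theorem concerns the structure normalized by (6). We have not compared its higher operations with those of [CV] or [S]. We make no claim about torsion coefficients or about the gravity conjecture of [CS].

**Method.** We write loops as traces of large matrices, and string operators as differential operators on those traces. This device, including the odd trace used below, follows Ginzburg–Schedler and Barannikov [GS, B]. The normalization and the use of self-duality adapt Pridham's quantization of shifted symplectic structures [P]. Constant loops are removed by solving the same equations with parameters. An elementary expansion then becomes a volume-preserving change of variables. The link between simple homotopy types and volume forms appears in [NS2].

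## 2. Loops as words

Order the vertices of a finite simplicial complex $K$. Let $A=A(K)$ be the following dg category. Its objects are the vertices. It is freely generated by one arrow $x_\sigma$ of degree $\dim\sigma-1$ for each simplex of positive dimension, running from the first vertex to the last, and the edges are made invertible. The differential is

$$\partial x_{0\dots k}=\sum_{0<i<k}(-1)^i\big(x_{0\dots i}\,x_{i\dots k}-x_{0\dots\hat\imath\dots k}\big).\tag{2}$$

We use two classical facts. First, $A$ is naturally quasi-equivalent to the category of chains on Moore paths between vertices (Adams; see [HT] and [RT, §2]). Second, its Hochschild and cyclic complexes compute $C_*(LK)$ and $C_*^{S^1}(LK)$, compatibly with the Connes and Gysin sequences [G].

For a bimodule $N$, write $N_\natural=N\otimes_{A^e}A$ for its closed words modulo graded rotation. Define

$$C(K)=A_\natural/(\text{identities}),\qquad I(K)=\sum_\sigma C(\sigma),\qquad \mathcal L(K)=\mathrm{cone}(I\to C)=C\oplus Y.$$

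Thus $Y$ is $I$ shifted upward by one. Our operations will act on $\mathcal L(K)$.

**Lemma 1.** *$H_*\mathcal L(K)=\mathbb H(K)$, naturally for order-preserving inclusions. The same holds if $I$ is replaced by $\sum_U C(U)$, for any finite cover by subcomplexes whose nonempty intersections are contractible.*

*Proof.* Let $K^1$ be the one-skeleton. Filtering by degree removes $\partial$ and leaves a tensor algebra over $A(K^1)$ on a free bimodule. In positive degree, its cyclic complex is quasi-isomorphic to its cyclic words.

In degree zero, the cyclic complex computes $C_*^{S^1}(LK^1)$. Each nontrivial conjugacy class contributes one copy of $\mathbb Q$, and the trivial class contributes $C_*^{S^1}(K^1)$. Hence $C(K)\simeq C_*^{S^1}(LK,K^1)$ naturally.

Since $C(U)\cap C(U')=C(U\cap U')$, Mayer–Vietoris identifies $\sum C(U)$ with $C_*^{S^1}(K,K^1)$. Take the cone. ∎

Let $P$ be the free bimodule on letters $\mathsf dx_\sigma$ of degree $|x_\sigma|-1$ and loops $\phi_v$ of degree $-2$ at the vertices. Extend $\mathsf d$ to a derivation $A\to P$, and put

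$$\partial\phi=0,\qquad \partial(\mathsf dx)=-\mathsf d\partial x+[\phi,x].$$

This is the standard finite semifree resolution of $A$, shifted by $-2$. The map to $A$ is $\phi\mapsto1$, $\mathsf dx\mapsto0$.

Put $\mathrm{DR}^0=C$. For $n\geq1$, let $\mathrm{DR}^n$ be $(P^{\otimes_An})_\natural$ modulo cyclic permutations. The complex of *forms* is $\mathrm{DR}=\prod_n\mathrm{DR}^n$, with differential $\delta=\partial+\mathsf d$, where $\mathsf d\mathsf dx=\mathsf d\phi=0$. Let $F^n=\prod_{j\ge n}\mathrm{DR}^j$.

**Lemma 2.** *There are chain maps*

- *$\kappa:C_*(K)\to F^2$ of degree $-4$, with $\kappa(v)=\frac12\phi_v^2$ and $\kappa(\sigma)\in\mathrm{DR}(\sigma)$;*
- *$\tilde f=f+f_1+\cdots:I\to\mathrm{DR}$ lifting the inclusion $f:I\to C$, with $\tilde f(C(\sigma))\subset\mathrm{DR}(\sigma)$.*

*Choices extend from subcomplexes. They are unique up to homotopies with values in $F^2$ and $F^1$, respectively.*

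*Proof.* For a simplex and $n\geq1$, the complex $(P^{\otimes_A n})_\natural$ computes the shifted Hochschild homology of a point. So $F^n(\sigma)$ has no homology above degree $-2n$, and in that degree its homology is spanned by the common class of the $\phi_v^n$. Acyclic carriers give the claims about $\kappa$.

For $\tilde f$, induct on the degree of a basis word $e$, working in the smallest simplex containing it. The cycle $\tilde f(\partial e)-\delta e\in F^1$ has degree at least $-1$, so it bounds in $F^1$. Homotopies are constructed in the same way. ∎

## 3. A calculus of string operators

### Traces

Let $|t|=m$. We use the following symmetric Frobenius algebras $\mathfrak a$.

- For $m$ even, take matrices of size $N|N$ over $\mathbb Q[t^{\pm1}]$, with $\mathrm{Tr}=t\cdot\mathrm{str}$ and $\hbar=t^2$.
- For $m$ odd, take $\mathrm{Mat}_N(\mathbb Q[t^{\pm1}])$ over the ground ring $\mathbb Q[t^{\pm2}]$, with $\mathrm{Tr}(a+tb)=t^2\,\mathrm{tr}\,b$ and $\hbar=t^2/2$. Here $t$ is odd, but $t^2\neq0$.

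In both cases $\mathrm{Tr}$ has degree $m$ and $\mathrm{Tr}\,1=0$. For dual bases $e_i,e^i$, a calculation with matrix units gives

$$\sum\pm\mathrm{Tr}(ae_i)\,\mathrm{Tr}(e^ib)=\mathrm{Tr}(ab),\qquad \sum\pm\mathrm{Tr}(e_i\,a\,e^i\,b)=\hbar^{-1}\,\mathrm{Tr}\,a\;\mathrm{Tr}\,b.\tag{3}$$

The signs depend only on parities. We call these rules *merging* and *splitting*. Since $\mathrm{Tr}\,1=0$, left and right multiplication operators on $\mathfrak a$ have supertrace zero.

Replace each letter by a generic element of $\mathfrak a$ of the same degree, and call its coordinates *entries*. As $N$ varies, these evaluations separate formal polynomials in $\hbar$ and traces of nonempty cyclic words. Indeed, block sums and polarization reduce this to linear independence of single traces. To detect a cyclically reduced word, let its letters act by matrix units with independent generic coefficients along a cycle spelling the word, and complete the invertible letters to permutations by long detours.

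We may therefore prove identities between formal traces by ordinary graded calculus in the entries. This also fixes all signs. From now on, cyclic words and forms are regarded as traces.

### Symbols

Add a letter $c_v$ of degree $-1$ at each vertex, called a *ghost*. Define the square-zero vector field

$$Qx=\partial x-[c,x],\qquad Qc=-c^2 .$$

On ghost-free traces it equals $\partial$.

Let $w$ run over the entries of the $x_\sigma$ and $c_v$. Introduce momenta $p_w$ of degree $2m-|w|$. They assemble into letters running in the opposite direction. For each element $y$ of a basis of $Y$, shifted upward by $m$, introduce a parameter $\eta_y$. The differential $d_Y$ acts dually on these parameters.

A *symbol* is a formal series in $p,\eta,\lambda$ whose coefficients are functions of $w$. Let $\mathrm{Op}$ be the symmetric (Weyl) ordering, with

$$p_w\mapsto\lambda\hbar\,\partial_w,\qquad \eta_y\mapsto\lambda\hbar\,\partial_y .$$

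Composition of operators is the Moyal product $*$. Put

$$\{a,b\}=(\lambda\hbar)^{-1}[a,b]_*,\qquad \hat a=(\lambda\hbar)^{-1}\mathrm{Op}(a).$$

A *contraction* applies $\lambda\hbar\sum\partial_w\partial_{p_w}$ to one chosen letter and one chosen momentum letter. The bracket is a sum of terms with an odd number of contractions between $a$ and $b$.

A symbol is *standard* if it is a sum of terms

$$\lambda^{\ell}\hbar^{g}\,\eta_{y_1}\cdots\eta_{y_r}\,\mathrm{Tr}\,u_1\cdots\mathrm{Tr}\,u_b,\qquad b\ge1,\quad g\ge0,\quad \ell=2g+b-1,\tag{4}$$

where the $u_i$ are closed words containing $n$ momentum letters in all. We require finitely many terms for each $\ell,n,y_1,\dots,y_r$.

The term (4) has *stage* $(\ell,r,n)$ and *weight* $\ell+r+n-1$. It is *even* if $\ell$ is even. Stages are ordered lexicographically.

By (3), a contraction raises both $\ell$ and $2g+b$ by one and does not lower $g$. The first contraction between two symbols is a merge. Hence standard symbols are closed under the bracket, weights add, and even symbols form a subalgebra. The operator $E$ that multiplies (4) by $\ell+n-1$ is a derivation of the bracket.

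Let $\mathfrak g$ be the space of *ghost-free even standard symbols of positive weight*. Momenta of ghosts are allowed in $\mathfrak g$. Regard $f$ and $\tilde f$ as expressions linear in $\eta$, and put

$$H_Q=\sum(Qw)\,p_w,\qquad H_0=H_Q+f.$$

Then $d_YH_0+\frac12\{H_0,H_0\}=0$.

Also $\{H_0,\mathfrak g\}\subset\mathfrak g$. To see that no ghosts appear, differentiate with respect to a ghost entry. The derivative of $H_Q$ is a quadratic symbol generating a conjugation, and it commutes with all traces of closed words.

We write $\partial$ for the part of $d_Y+\{H_0,-\}$ that preserves the stage.

**Lemma 3.** *Suppose $H\in H_0+\mathfrak g$ has degree $2m-1$ and $d_YH+\frac12\{H,H\}=0$. Then $\Delta=d_Y+\hat H$ is an IBL$_\infty$ structure on $\mathcal L(K)$. A solution over $\mathbb Q[\tau,d\tau]$ gives an isomorphism between the structures at $\tau=0$ and $\tau=1$, with linear part the identity.*

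*Proof.* The equation says that $\Delta^2=0$. We have $\hat H_Q=Q+\frac12\operatorname{div}Q$. The divergence vanishes, because $\partial x$ does not involve $x$ and multiplication operators have supertrace zero. So $d_Y+\hat H_0$ is the differential of $\mathcal L$.

Apply a term of weight $q>0$ to a product of inputs, and suppose it differentiates exactly $k$ of them. Each of these inputs requires a merge or an $\eta$, which contributes a factor $\hbar$. No contraction lowers the power of $\hbar$. So that power is $k+g-1$ for some $g\ge0$. At least one trace remains, and counting as in (4) shows that the number $l$ of outputs satisfies $q=k+l+2g-2$.

A term with $k=0$ would have degree at least $ml+2m(g-1)=mq>0$, since ghost-free words have nonnegative degree. So no such term occurs in an operator of degree $-1$ or $0$. This is where we use $d\ge4$. Thus $\Delta$ has the form (1).

For a solution $H_\tau+d\tau\,\zeta_\tau$ we get $\dot\Delta_\tau=[\Delta_\tau,\hat\zeta_\tau]$. Here $\hat\zeta_\tau$ has positive weight and, by the same argument, the form (1). Its ordered exponential converges and intertwines the endpoints. Expanded as a sum over graphs, it is the exponential of the sum over connected graphs. A connected graph of total genus $g$ with $k$ inputs carries $\hbar^{k+g-1}$. This is the defining form of an IBL$_\infty$ morphism. ∎

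### Symmetrized substitution

For a polynomial $F(z^1,z^2,\dots)$ and symbols $Z^i$, define $F[Z]$ by substituting $Z$ and averaging the $*$-product of each monomial over all orders.

**Lemma 4.** *There are universal rational numbers $c_\Gamma$ such that*

$$F[Z]=F(Z)+\sum_\Gamma c_\Gamma\,\Gamma(Z^{i_1},\dots,Z^{i_v})\,(\partial_{i_v}\cdots\partial_{i_1}F)(Z).\tag{5}$$

*Here $\Gamma$ runs over graphs with $v$ vertices, none isolated, and a positive even number $e\ge v/2$ of edges. Each edge denotes contraction between its ends.*

*Proof.* A multiple $*$-product is the ordinary product after applying $\exp(\frac12\sum_{i<j}\Pi_{ij})$, where $\Pi_{ij}=-\Pi_{ji}$ contracts factors $i$ and $j$. Expand and average. The coefficient of a graph does not depend on the untouched factors. Reversing the order shows that it vanishes when $e$ is odd. ∎

Formula (5) also defines $F[Z]$ when $F$ contains inverses of edges and those edges are substituted for themselves. The identities we prove for polynomials then persist, because at each order both sides are differential operators in $F$.

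Each term of (5) is an ordinary substitution followed by an even number of contractions. So if ordinary substitution produces even standard terms, symmetrized substitution does too.

## 4. The normalized solution

Now let $K$ be a Poincaré complex as in the Theorem. Choose a fundamental cycle and put

$$\omega=\kappa[K]=\omega_2+\omega_3+\cdots,\qquad \Omega=\omega-\tilde f .$$

As a trace, $\Omega$ has degree $2m-1$. It is closed for $\delta$, which now includes $d_Y$.

Let $T$ be the free $A$-bimodule on the momentum letters, with differential $\{H_Q,-\}$ at $c=0$. It is the shifted dual of $P$, with $\mathsf dc_v=\phi_v$. For a quadratic single-trace symbol $q$, define bimodule maps

$$\omega^\flat:T\to P,\quad p_w\mapsto\frac{\partial\omega_2}{\partial(\mathsf dw)},\qquad\qquad q^\sharp:P\to T,\quad \mathsf dw\mapsto\{q,w\}.$$

The derivative is a left derivative. The map $\omega^\flat$ is a chain map, and $[\partial,q^\sharp]=(\partial q)^\sharp$.

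**Lemma 5.** *$\omega^\flat$ is a homotopy equivalence.*

*Proof.* Both bimodules are finite semifree and $A$ is nonnegatively graded. So it suffices to check after changing coefficients to $H_0A$, the linearized fundamental groupoid. Then $P$ and $T$ become simplicial chains and cochains with the same local coefficients. The two-form part of $\kappa$ becomes a diagonal approximation carried by simplices. Hence $\omega^\flat$ becomes cap product with $[K]$. ∎

Regard a form as a function of variables $w$ and $\delta w$, by putting $\mathsf dw=\delta w-Qw$. On ghost-free traces, the derivation $w\mapsto\delta w\mapsto0$ is the differential of §2. For $H\in H_0+\mathfrak g$ of degree $2m-1$, define

$$\mu_H(F)=F\big[w,\{H,w\}\big],\qquad D=d_Y+\{H,-\},\qquad R=d_YH+\tfrac12\{H,H\}.$$

**Lemma 6.** *For every form $F$, $\mu_H(F)$ is a well-defined ghost-free even standard symbol. Moreover*

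$$D\mu_H(F)=\mu_H(\delta F)+\mu_H'(F;R),$$

*where $\mu_H'(F;h)$ is the first variation of $\mu_H(F)$ in the direction $h$.*

*Proof.* Ordinary substitution sends $\mathsf dw$ into the ideal $(p,\eta,\lambda)$. By (5), stage $(\ell,r,n)$ therefore involves only forms of degree at most $n+r+2\ell$. This gives convergence. The result is even and standard by Lemma 4.

Let $\iota$ be differentiation with respect to a ghost entry. Let it act on forms with $\iota(\delta w)=\iota(Qw)$, so that $\iota(\mathsf dw)=0$. On symbols we also have $\iota\{H,w\}=\iota(Qw)$. These expressions are linear in the $w$'s, so $\iota$ commutes with symmetrization. Hence $\iota\mu_H(F)=\mu_H(\iota F)=0$.

Finally, $D$ is a derivation of $*$, with $Dw=\{H,w\}$ and $D\{H,w\}=\{R,w\}$. This gives the formula. ∎

**Definition.** A *normalized solution* is a pair $H\in H_0+\mathfrak g$, $\xi\in\mathfrak g$, of degrees $2m-1$ and $2m$, such that

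$$R=0,\qquad S:=\mu_H(\Omega)-EH-D\xi=0,\tag{6}$$

and such that $\pi^\sharp$ is a homotopy inverse of $\omega^\flat$. Here $\pi$ is the component of $H$ at stage $(0,0,2)$.

The first equation is the master equation. The second says that, up to homotopy, rescaling the coupling constant is the deformation defined by $\Omega$ itself.

Both equations hold automatically in weights at most zero. At stage $(0,0,2)$ they read

$$\partial\pi=0,\qquad \omega_2(\pi^\sharp)-\pi=\partial\xi_2 .\tag{7}$$

Here $\xi_2$ is the corresponding component of $\xi$, and $\omega_2(\psi)$ is the result of substituting $\psi(\mathsf dw)$ for $\mathsf dw$.

**Lemma 7.** *Suppose $(H,\xi)$ satisfies (7) and $\theta=\pi^\sharp\omega^\flat$ is homotopic to the identity. Then the later stages can be corrected to give a normalized solution. If (6) already holds after restriction to a subcomplex of $Y$, the corrections vanish there. The same is true over $\mathbb Q[\tau,d\tau]$, relative to $\tau=0,1$.*

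*Proof.* Write $\theta=1+[\partial,G]$. Extend $\theta$ and $G$ to derivations $\nu$ and $G$ acting on momentum letters. At stage $s=(\ell,r,n)$ we have $\nu=n+[\partial,G]$, and so

$$\nu-E=(1-\ell)+[\partial,G].\tag{8}$$

Since $\ell$ is even, $1-\ell\ne0$.

Let $s>(0,0,2)$ have positive weight. Adding $(h,\zeta)$ to $(H,\xi)$ at stage $s$ does not change $(R,S)$ at earlier stages. At stage $s$ it adds

$$\big(\partial h,\ (\nu-E)h-\partial\zeta\big).$$

Indeed, the only contribution of $h$ to $\mu_H(\Omega)$ at this stage puts $\{h,w\}$ in one slot of $\omega_2$ and $\{\pi,w\}$ in the other. That contribution is $\nu h$. Every other contribution raises $\ell$, or else $r$, or else $n$.

Suppose $R$ and $S$ vanish before stage $s$. By the Jacobi identity and Lemma 6,

$$DR=0,\qquad DS=\mu'_H(\Omega;R)-ER-\{R,\xi\}.$$

At stage $s$ these give $\partial R_s=0$ and $\partial S_s=(\nu-E)R_s$. Set

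$$h=\frac{GR_s-S_s}{1-\ell},\qquad \zeta=Gh.\tag{9}$$

By (8), $\partial h=-R_s$ and $S_s+(\nu-E)h=\partial\zeta$. So both errors vanish at stage $s$.

Induct over the well-ordered set of stages. Each component is changed once. The relative statements follow from the linearity of (9). ∎

**Existence.** Homotopic maps $\psi$ give homologous cycles $\omega_2(\psi)$. The chain rule gives

$$\omega_2(\psi)^\sharp=\psi\,\omega^\flat\,\psi^{t},$$

where transposes refer to the pairing $\sum\mathsf dw\,p_w$. The maps $\omega^\flat$ and $q^\sharp$ are their own transposes.

Choose a homotopy inverse $\psi$ of $\omega^\flat$ and put $\pi=\omega_2(\psi)$. Then $\omega^\flat\psi^t\simeq1$, so $\pi^\sharp\simeq\psi$. This homotopy supplies $\xi_2$ in (7). Now apply Lemma 7.

For §6 we note that at stage $(0,1,1)$ one may take

$$H_{0,1,1}=\pi^\sharp f_1,\qquad \xi_{0,1,1}=\xi_2^\sharp f_1 .\tag{10}$$

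Indeed $\partial f_1=-\mathsf df$, so $R_{0,1,1}=\partial(\pi^\sharp f_1)+\{\pi,f\}=0$. Also $[\partial,\xi_2^\sharp]=(\theta-1)\pi^\sharp$ by (7), so

$$S_{0,1,1}=(\theta-1)\pi^\sharp f_1-\{f,\xi_2\}-\partial(\xi_2^\sharp f_1)=0 .$$

**Uniqueness.** By Lemma 2, changing $\kappa$, $\tilde f$ or the fundamental cycle changes $\Omega$ by a boundary $\delta\beta$ with $\mu_H(\beta)\in\mathfrak g$. By Lemma 6 this is absorbed into $\xi$. So consider two solutions for the same $\Omega$, with quadratic terms $\pi$ and $\pi'$.

The maps $\pi^\sharp$ and $\pi'^\sharp$ are homotopic, so (7) gives $\pi'-\pi=\partial\gamma$. Work over $\mathbb Q[\tau,d\tau]$, including its differential in $\partial$. Put $\pi_\tau=\pi+\partial(\tau\gamma)$ and interpolate all other components linearly. Then $\pi_\tau^\sharp\omega^\flat\simeq1$.

The error $S_{0,0,2}$ is a cycle vanishing at both ends. Up to a boundary relative to the ends, it equals $d\tau\,\alpha$ for some cycle $\alpha$. Replace $\gamma$ by $\gamma-\alpha$. Since $d\tau^2=0$, this changes the error by exactly $-(\nu-1)(d\tau\,\alpha)$. By (8), that change is relatively homologous to $-d\tau\,\alpha$. The remaining error can therefore be absorbed into $\xi_2$.

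Lemma 7 now joins the two solutions, and Lemma 3 gives an isomorphism. With Lemma 1, this proves (A) for a fixed ordering of the vertices.

## 5. Simple homotopy invariance

Let $K\subset K'$ be an elementary expansion, adding a simplex and a free face of it. Order the vertices compatibly. Let $a$ be the letter of the new simplex and $a'$ that of the free face. If the face is a vertex, $a'$ is its ghost. From (2) and the definition of $Q$,

$$Qa=\pm\,u\,a'\,u'+(\text{terms without }a'),$$

where $u,u'$ are identities or edges other than $a'$. In particular they are invertible.

Let $w$ denote the entries belonging to $K$. These, together with the entries of $a$ and $Qa$, form a new coordinate system for $K'$. In it, the partial derivative with respect to $w$ is

$$\tilde\partial_w=\partial_w\mp\big(u^{-1}\,\partial_w(Qa)\,u'^{-1}\big)\cdot\partial_{a'} .$$

These vector fields have three properties.

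1. *They are ghost-free.* Each term of $Qa$ containing a ghost is a product of that ghost and $a$.
2. *They are divergence-free.* The divergence is the supertrace of a sum of left and right multiplications.
3. *They decouple the differential.* On $K'$ we have $Q=\sum(Qw)\tilde\partial_w+\sum(Qa)\tilde\partial_a$, and the second sum commutes with every $w$ and $\tilde\partial_w$.

Let $\tilde p_w$ be the linear symbol of $\tilde\partial_w$. By property 2, $\mathrm{Op}(\tilde p_w)=\lambda\hbar\,\tilde\partial_w$. For a symbol $F$ on $K$, put $jF=F[w,\tilde p]$. Then $\mathrm{Op}(jF)$ is $\mathrm{Op}(F)$ with each $\partial_w$ replaced by $\tilde\partial_w$.

It follows that $j$ preserves $*$ and commutes with $E$, and that $\mathrm{Op}(jF)$ agrees with $\mathrm{Op}(F)$ on functions of the old variables. By property 1 and Lemma 4, $j$ preserves ghost-free even standard symbols. By property 3, it intertwines the brackets with the symbols $H_Q$ of $K$ and $H'_Q$ of $K'$.

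Choose $\kappa$ and $\tilde f$ on $K'$ extending those on $K$, and use the same fundamental cycle. Given a normalized solution on $K$, put

$$H'=H'_Q+j(H-H_Q),\qquad \xi'=j\xi .$$

For old entries we have $\{H',w\}=j\{H,w\}$. Hence $\mu_{H'}(\Omega)=j\mu_H(\Omega)$, and $(H',\xi')$ satisfies (6) with parameters in $Y(K)$.

In the new coordinates, $P(K')$ and $T(K')$ are the bimodules induced from $K$ plus contractible summands. The new maps $\omega^\flat$ and $\pi^\sharp$ are the old ones extended by zero, so they remain homotopy inverse. By Lemma 7, the solution extends from $Y(K)$ to a normalized solution with parameters in $Y(K')$.

The added terms differentiate only with respect to new variables $y$ in at least one factor, so they vanish on $\mathrm{Sym}\,\mathcal L(K)$. Thus the inclusion $\mathcal L(K)\subset\mathcal L(K')$ commutes strictly with every $\mathfrak p_{k,l,g}$. It is a quasi-isomorphism by Lemma 1. Together with uniqueness, this proves (C) for an expansion.

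Two orderings of $K$ can be placed on the two ends of a triangulated cylinder, which collapses to either end. So the ordering is immaterial, and (A) is proved.

By Whitehead's theorem [W], a simple homotopy equivalence of finite simplicial complexes is homotopic to a composite of elementary expansions and collapses. Every intermediate complex inherits a fundamental class and Poincaré duality. This proves (C). ∎

## 6. Locality and the Chas–Sullivan operations

Let $K_i$ be the iterated barycentric subdivisions of a smooth triangulation of $M$. By (C), we may compute on any of them.

The *support* of a term is the union of the simplices of its letters. This includes the letters of $y$ for a factor $\eta_y$, and the input letters for a map. A sequence of symbols or maps is *local* if, in each stage, the largest diameter of the support of a term tends to zero.

### Locality of all operations

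Sending edges to $1$ and higher arrows to $0$ augments $A$, and turns $P$ and $T$ into simplicial chains and cochains.

Let $B$ be a subcomplex which is a $d$-ball. Words in $B$ with fixed endpoints form subcomplexes of $A$, $P$ and $T$, where for $T$ the momentum must belong to an interior simplex. Since $A(B)$ is quasi-equivalent to $\mathbb Q$, these subcomplexes are quasi-isomorphic to $\mathbb Q$, $C_*(B)$ and $C^*(B,\partial B)$. Each has one-dimensional homology.

Cover $M$ by the interiors of small vertex stars. It follows that all three bimodules are *locally acyclic*: for each $\varepsilon>0$ there is $\varepsilon'>0$ such that, for large $i$, every cycle of diameter less than $\varepsilon'$ and augmentation zero bounds a chain of diameter less than $\varepsilon$.

The map $\omega^\flat$ is local. It preserves the augmentations, because it reduces to cap product with $[M]$. Induction over the generators, in $d+1$ steps, gives a local homotopy inverse $\psi$ and local homotopies. Hence $\pi$, $\xi_2$ and $G$ can be chosen local.

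In each stage, recursion (9) forms connected contractions of boundedly many local terms, with a bound independent of $i$. Contracted letters belong to the same simplex. So $H$ is local, which is the locality assertion in (B).

### The binary operations as reconnections

Fix a finite cover by subcomplexes with contractible nonempty intersections, whose interiors cover $M$. Second derived neighbourhoods of the closed simplices of $K_0$ will do. Call a word or loop *small* if it lies in one member of the cover. By Lemma 1, we may compute modulo $Y$ and small words.

The Chas–Sullivan operations are

$$c_2=\pm\,\mathsf{er}\circ\bullet\circ(\mathsf{mk}\otimes\mathsf{mk}),\qquad s_2=\pm(\mathsf{er}\otimes\mathsf{er})\circ\vee\circ\mathsf{mk}.$$

Here $\bullet$ and $\vee$ are the loop product and coproduct, $\mathsf{mk}$ marks a loop in all possible ways, and $\mathsf{er}$ erases the mark. Marking a family of constant loops gives a degenerate chain, which is how $\mathsf{mk}$ is defined on relative classes.

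In our model, $P_\natural$ is the Hochschild complex, $\mathsf{er}$ is induced by $P\to A$, and Connes' map is $\mathsf d:C\to P_\natural$ [CQ]. On constant loops, a null-homotopy of this map carried by simplices is unique up to homotopy, by the argument of Lemma 2. So $\mathsf{mk}:\mathcal L\to P_\natural$ is $\mathsf d$ on $C$ and $f_1$ on $Y$.

View $\pi$ as a reconnection $P\otimes P\to A\otimes A$, linear at all four ends. Define $J:P_\natural\to(P\otimes_AP)_\natural$ by $J(eu)=\pm e\,\mathsf du$, for a generator $e$ of $P$ and $u\in A$.

By (10), the weight-one part of $H$ is $\pi+\pi^\sharp f_1$ plus terms without momenta. For large $i$, the terms without momenta produce only small outputs. Any contraction of $\pi$ or $\pi^\sharp f_1$ with itself also splits off a small output. Therefore, modulo small words,

$$\mathfrak p_{2,1,0}=\pm\,\pi\circ(\mathsf{mk}\otimes\mathsf{mk}),\qquad 2\mathfrak p_{1,2,0}=\pm\,\pi\circ J\circ\mathsf{mk}.\tag{11}$$

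### Comparison with geometry

It remains to identify $\pi$ and $\pi J$ with the loop product and coproduct, followed by erasing marks. This is the comparison of [RT, Theorem 1.2]. We give the argument in the form needed here, working in any fixed range of degrees.

Replace the strict inverses of edges by homotopy inverses, as in [RT]. The resulting category maps onto $A$ by a quasi-equivalence over each subcomplex, compatibly with $\mathsf d$ and $J$. Cycles and local maps lift along it. We may thus use Adams' functor $\rho$ from $A$ to normalized singular chains on Moore paths.

By local acyclicity, $\rho$ extends to a local bimodule map from $P$ to chains on paths with one marked point. Likewise $\pi$ lifts to a local map $\tilde\pi:P\otimes P\to P\otimes P$.

*Reconnection.* Let $\Theta$ cap a chain of pairs of marked paths with a Thom cocycle of the diagonal, pulled back by the marks, and then reconnect along the short geodesic. The shuffle product is a coalgebra map, so $\Theta$ is linear at all four ends. The loop product applies $\Theta$ to two marked loops. The loop coproduct sweeps a second mark around one loop and then applies $\Theta$, modulo small loops [HW, Theorem A].

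Both $\Theta(\rho\times\rho)$ and $(\rho\times\rho)\tilde\pi$ are local chain maps on $P\otimes P$, linear at the ends, with locally acyclic target. By induction on pairs of generators, such a map is determined up to local linear homotopy by its augmentation. That augmentation is a class in

$$H^d(M\times M,\ M\times M\setminus\text{diagonal})=\mathbb Q .$$

The first map gives the Thom class by definition. The second gives it, up to the sign convention, because $\pi^\sharp$ inverts cap product with $[M]$. So the two maps are locally homotopic. This identifies the product.

*Sweeping.* Let $\mathcal E$ be the space of loops with two ordered marks. Let $\mathcal R_0$ and $\mathcal R_1$ be the open subsets where the first or the second arc, respectively, stays in a sufficiently small ball about the first mark. All three spaces are equivalent to $LM$, and $\mathcal R_0\cap\mathcal R_1\simeq M$. Taking the $\mathcal R_0$ part of the boundary and erasing the second mark therefore gives an isomorphism

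$$H_{*+1}(\mathcal E,\mathcal R_0\cup\mathcal R_1)\cong H_*(LM,M).$$

Its inverse is the sweep.

For a cycle $z\in P_\natural$, the formula for $\partial\mathsf d$ gives $\partial Jz=J_0z+J_1z$. Here the second mark lies just after, respectively just before, the first mark and in the same simplex. Erasing the second mark in $J_0z$ kills all terms except those of the form $e\,\phi\,u$, and these give $\pm z$. Algebraic and geometric erasure are locally homotopic, again by local acyclicity. Hence $\rho(Jz)$ represents the sweep of $\rho(z)$, up to sign.

The local homotopy between the two reconnections sends $J_0z$ and $J_1z$ to pairs containing a small loop. Thus $\tilde\pi J$ induces the loop coproduct. With (11), this proves (B). ∎
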